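\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\pa}{\partial}
\newcommand{\ii}{\mathrm i}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\br}[1]{[\![#1]\!]}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{The wave equation on almost every H\"older space-time}
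\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the wave equation for an arbitrary $C^\alpha$ metric, $\alpha>1/2$, becomes well posed, with probability one, after an arbitrarily small random change of lapse and shift that depends on time alone. The exponent $1/2$ cannot be lowered. For $\alpha$ close to one the change can be taken small in $C^1$, so that almost every $C^\alpha$ metric is generalised hyperbolic.
\end{abstract}

\section{Introduction}

A space-time may be too rough to have a geodesic flow and still carry a deterministic field theory. Clarke~\cite{Cl} therefore proposed to count as singular only what obstructs the evolution of test fields, and introduced the term \emph{generalised hyperbolicity} for the absence of such obstructions. The basic question of this programme is how rough a metric can be before waves cease to propagate on it.

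Clarke's own work was aimed at shell crossings, and Vickers and Wilson~\cite{VW} dealt with cosmic strings. Grant, Mayerhofer and Steinbauer~\cite{GMS} treated a large class of bounded metrics in Colombeau's algebra; for Lipschitz metrics see~\cite{SV}. The method of~\cite{GMS} applies Gronwall's lemma to the energy of a regularised problem. It needs a timelike vector field whose covariant derivative grows at most logarithmically under regularisation, and the authors saw no way of weakening this requirement within their framework. The same limit appears in the theory of hyperbolic equations. The Cauchy problem is well posed, with a loss of derivatives, for log-Lipschitz coefficients~\cite{CDS,CL,CM} and under related conditions of Zygmund type~\cite{CDFM}.

This limit is real. There are coefficients, H\"older continuous of every order less than one, for which smooth data have no distributional solution~\cite{CDS,CL}, and in the presence of a potential uniqueness can fail as well~\cite{CJS}. Non-existence is even typical in the sense of Baire~\cite{GG1}. Ghisi and Gobbino~\cite{GG2} have recently constructed particular coefficients of much lower regularity, depending only on time, for which energy estimates survive. In relativity, however, an obstruction is taken seriously only if it withstands perturbation. It is therefore natural to ask whether the obstructions caused by H\"older roughness do so.

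In this paper we prove that they do not. Take any metric of class $C^\alpha$, $\alpha>1/2$, with arbitrary dependence on time and space. Change its lapse and shift by small random functions of time, whose law does not depend on the metric. Then almost surely the wave equation has unique finite energy solutions, with an arbitrarily small loss of derivatives, and they propagate causally. The spatial metric is left untouched, so nothing has been smoothed. For $\alpha<1/2$ no law has this property. For $\alpha\ge0.995$ the perturbation can be chosen small in $C^1$, hence more regular than the metric itself. In this range the metrics that fail to be generalised hyperbolic form a null set in the sense of prevalence.

That random translation improves a rough equation is the theme of regularisation by noise; see~\cite{CG,GaGu} for ordinary differential and transport equations, and~\cite{Ge} for differentiable noise. Two related recent results are~\cite{CHR}, on transport by H\"older velocity fields that are themselves random, and~\cite{BL}, on a weakly hyperbolic model operator. Our proof writes the growth of energy as the integral of a gradient along a unitary flow. We estimate this integral by the forward--backward martingale decomposition of Lyons and Zheng~\cite{LZ} (compare~\cite{GJ}), used here for operators in Schatten classes. The main difficulty is that a differentiable noise can be weaker than the forces it has to average. We overcome it by a downward induction on scales, in which the noise at each scale disposes of the errors made at coarser ones.

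Section~\ref{pre} fixes notation and describes the metrics and their perturbations. The results are stated in Section~\ref{main}. Section~\ref{int} introduces the operator-valued energy integrals, and Section~\ref{est} contains the central estimate. Section~\ref{aux} brings the wave equation into the required form. The proofs are completed in Section~\ref{proofs}, which is followed by some remarks on what remains open.

\section{Prerequisites}\label{pre}

\subsection{Paradifferential operators}

Let $\T=\R/2\pi\mathbb Z$, $X=(t,x)\in\T^{1+n}$ and $\pa=(\pa_0,\dots,\pa_n)$. We write $\pa^k$ and $\pa_\xi^l$ for arbitrary derivatives of order $k$ in $X$ and $l$ in $\xi$. Estimates containing them are meant for all orders, with constants depending on the order. Fix a smooth radial cut-off $0\le\chi\le1$, equal to one on the unit ball and supported in the ball of radius two. Put $P_{\le\kappa}=\chi(D_X/\kappa)$ and $P_\kappa=P_{\le\kappa}-P_{\le\kappa/2}$, except that $P_\kappa=P_{\le\kappa}$ for $1\le\kappa<2$. Sums over $\kappa$ or $\lambda$ run over geometric progressions of ratio two.

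In this subsection $1/2<\alpha<1$. The space $C^{\alpha-1}$ has the norm $\sup_\kappa\kappa^{\alpha-1}\|P_\kappa f\|_\infty$, and multiplication maps $C^\alpha\times C^{\alpha-1}$ continuously to $C^{\alpha-1}$~\cite[Ch.~2]{BCD}.

We identify a symbol $c(X,\xi)$ with the $t$-dependent operator $c(t,x,D_x)$ on $\R^n$. Juxtaposition means composition, and $c_1\cdot c_2$ is the pointwise product. The operations $\pa$, $\pa_\xi$, $P_\kappa$ act on symbols. An operator has \emph{order $m$} if it maps $H^r$ to $H^{r-m}$ for all $r$, uniformly in $t$.

For $\varrho\in\{\alpha,\alpha-1\}$, let $\Psi^m_\varrho$ consist of the symbols with
\[
\|\pa_\xi^lc(\cdot,\xi)\|_{C^\varrho}\lesssim\la\xi\ra^{m-l}
\]
whose frequencies in $X$ are at most $|\xi|/100$. Elements of $\Psi^m_\alpha$ have order $m$, and elements of $\Psi^m_{\alpha-1}\subset\Psi^{m+1}_\alpha$ have order $m+1-\alpha$. Let $\cR^m$ be the sum of $\Psi^m_{\alpha-1}$ and the operators of order $m$. If $c$ satisfies the above estimates with $\varrho=\alpha$, without the restriction on frequencies, we say that $c$ has degree $m$ and put $T_c=\chi(D_X/(c_0\la\xi\ra))c$. We take $c_0$ so small that the restriction on frequencies survives the finitely many products and adjoints formed below. With this convention we have the following form of Bony's calculus~\cite{Bo}.

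\begin{lemma}\label{calc}
Products of $\Psi^m_\alpha$ and $\Psi^{m'}_\varrho$, in either order, lie in $\Psi^{m+m'}_\varrho$, and $\cR^m\cR^{m'}\subset\cR^{m+m'+1}$. If $c,c'$ are scalar of degrees $m,m'$, then
\[
T_cT_{c'}-T_{c\cdot c'}\in\Psi^{m+m'-1}_{\alpha-1},\qquad T_c^*-T_{\bar c}\in\Psi^{m-1}_{\alpha-1}.
\]
\end{lemma}

\begin{proof}
Let $c_1\in\Psi^m_\varrho$ and $\la\xi\ra\sim\lambda$. Cut $c_1$ off to a slightly larger frequency region, and let $k(X,y)$ be its inverse Fourier transform in $\xi$. Then $\int|y|^l\|k(\cdot,y)\|_{C^\varrho}dy\lesssim\lambda^{m-l}$. The symbol of $c_1c_2$ is $\int k(X,y)e^{-\ii y\cdot\xi}c_2(X-y,\xi)\,dy$, so that
\begin{equation}\label{comp}
c_1c_2-c_1\cdot c_2=-\int_0^1\!\!\int k(X,y)e^{-\ii y\cdot\xi}\,y\cdot\pa_xc_2(X-\vartheta y,\xi)\,dy\,d\vartheta .
\end{equation}
The symbol of $c_1^*$ is $\int\overline{k(X+y,y)}e^{\ii y\cdot\xi}dy$. The claims follow from these formulae, the multiplication property, the bound $\|\pa^l_\xi(c-T_c)\|_{C^{\alpha-1}}\lesssim\la\xi\ra^{m-1-l}$, and $2(1-\alpha)<1$.
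\end{proof}

\subsection{A class of metrics}

Let $M=[0,1]\times\T^n$. By a \emph{$C^\alpha$ metric} we mean
\[
g=-N^2dt^2+h_{ik}(dx^i+\beta^idt)(dx^k+\beta^kdt)
\]
with $N,\beta,h\in C^\alpha(M)$, $N>0$ and $h$ positive definite. Every Lorentzian metric of class $C^\alpha$ agrees locally, in suitable coordinates, with one of these. We extend $g$ to $\T^{1+n}$ with the same properties. Put $a=N/\sqrt{\det h}$ and $A=N\sqrt{\det h}\,h^{-1}$. In terms of $U=(u,\pi)$, where $\pi=a^{-1}(\pa_t-\beta\cdot\nabla)u$, the equation $\Box_gu=0$ reads
\begin{equation}\label{wave}
\pa_tU=\cL U,\qquad \cL U=\big(\beta\cdot\nabla u+a\pi,\ \nabla\cdot(A\nabla u+\beta\pi)\big).
\end{equation}
Let $\cH^q=H^q(\T^n)\times H^{q-1}(\T^n)$. The operator $\cL$ maps $\cH^1$ to $\cH^0$ as soon as its coefficients are bounded. A \emph{finite energy solution} is a solution in $L^2([0,1];\cH^1)$, that is, a weak solution $u\in H^1(M)$. It is continuous in time with values in $\cH^{1/2}$.

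\begin{definition}
A continuous metric of the above form is \emph{generalised hyperbolic} if the following two conditions hold for all $t_0\in[0,1]$.
\begin{enumerate}
\item[(E)] For every $\delta>0$ and $U_0\in\cH^{1+\delta}$ there is a solution $U\in C([0,1];\cH^1)$ with $U(t_0)=U_0$ and $\sup_t\|U(t)\|_{\cH^1}\le C_\delta\|U_0\|_{\cH^{1+\delta}}$.
\item[(U)] Every finite energy solution is supported in $J^+(K)\cup J^-(K)$, where $K=\{t_0\}\times\supp U(t_0)$. In particular, it is determined by $U(t_0)$.
\end{enumerate}
Here $J^\pm$ are defined by Lipschitz causal curves, as in~\cite{ChG}.
\end{definition}

Given continuous functions $\ell:[0,1]\to(0,\infty)$ and $v:[0,1]\to\R^n$, let $g^{\ell,v}$ be the metric with
\[
\text{lapse }\ \ell(t)N,\qquad\text{shift }\ \ell(t)\beta+v(t),\qquad\text{spatial metric }\ h .
\]
Its wave equation is $\pa_tU=(\ell\cL+v\cdot\nabla)U$.

\subsection{A class of perturbations}\label{noise}

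Call $(\alpha,H)$, with $\alpha<1$ and $H>0$, \emph{admissible} if there are $0<\gamma<1<\theta$ and $0<\sigma<\alpha$ such that
\begin{enumerate}
\item[(P1)] $\gamma(H+\frac12)<\sigma$,
\item[(P2)] $1+\theta(2-\alpha)-2\gamma<\sigma$,
\item[(P3)] $1-\gamma(1-H)-\theta(\alpha-\sigma)<\sigma$,
\item[(P4)] $\theta<\gamma(1+H)$ and $\theta<2-\gamma$,
\item[(P5)] $\sigma\gamma(\theta-1)<(1-\sigma)(1-\gamma)$.
\end{enumerate}
By (P1) and (P4), $\sigma>1/2$. We use two kinds of admissible pairs.
\begin{itemize}
\item Any pair with $0<H<\alpha-\frac12$. Choose $\sigma\in(H+\frac12,\alpha)$, then $\gamma$ close to one, and then $\theta$ close to one.
\item The pair $(0.995,\,1.001)$, with $\sigma=0.9$, $\gamma=0.599$, $\theta=1.07$. The left sides of (P1)--(P3) are less than $0.8992$, $0.878$ and $0.899$. In (P5) the left side is less than $0.038$ and the right side is $0.0401$.
\end{itemize}
Fix an admissible pair. Choose $\epsilon>0$ so small that $\gamma(1+\epsilon)<1$, that $\sigma':=\sigma(1+\epsilon)^{n+2}<\alpha$, and that (P3) and (P5) remain true with $\sigma'$ in place of $\sigma$ on their left sides.

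For a large number $\mu_0$ and $j\ge0$ put
\[
\mu_{j+1}=\mu_j^{1+\epsilon},\qquad\tau_j=\mu_j^{-\gamma},
\]
and let $i(j)\in\{0,\dots,n\}$ be the residue of $j$ modulo $n+1$. The intervals $[m\tau_j,(m+1)\tau_j]$ are the \emph{cells of level $j$}. Fix $\phi\in C_c^\infty(0,1)$ with $\int\phi=1$, and let $r_{j,m}=\pm1$ be independent fair signs. On the $m$th cell put $r_j(s)=r_{j,m}$ and $\phi_j(s)=\phi(s/\tau_j-m)$. With $e_0,\dots,e_n$ the standard basis of $\R^{1+n}$, define
\[
b=\sum_jb_j,\qquad b_j=\tau_j^H\,r_j\,\phi_j\,e_{i(j)} .
\]
For $H_0<H$ the norm $\|b\|_{C^{H_0}}$ is as small as we please if $\mu_0$ is large. In particular we assume $|b|\le1/2$.

Let $t_*$ be uniformly distributed on $[-2\pi,0]$ and independent of the signs. Define the path $X_s$, $0\le s\le16$, by
\[
X_0=(t_*,0),\qquad\dot X_s=e_0+b(s).
\]
Its time component $t(s)$ increases through $[0,1]$. Our random perturbation is
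\begin{equation}\label{lv}
\ell(t(s))=\frac1{1+b^0(s)},\qquad v^i(t(s))=-\frac{b^i(s)}{1+b^0(s)} .
\end{equation}
For an operator $B$, let $B(X)$ be the operator in the variable $y\in\T^n$ with symbol $B(X+(0,y),\xi)$. The $C^1$ change of coordinates $(t,x)=X_s+(0,y)$ turns the wave equation of $g^{\ell,v}$ into
\begin{equation}\label{shaken}
\pa_sU=\cL(X_s)U .
\end{equation}

\section{The main result}\label{main}

\begin{theorem}[Almost sure generalised hyperbolicity]\label{thm1}
Let $n\ge1$ and $1/2<\alpha<1$. Suppose that either
\[
\text{\rm(a)}\quad 0<H_0<\alpha-\tfrac12,\qquad\text{or}\qquad\text{\rm(b)}\quad\alpha\ge0.995\ \text{ and }\ H_0=1 .
\]
For every $\varepsilon_0>0$ there is a probability measure $\mathbb P$ on the pairs $(\ell,v)$ with $\|\ell-1\|_{C^{H_0}}+\|v\|_{C^{H_0}}\le\varepsilon_0$ which has the following property. For every $C^\alpha$ metric $g$, the metric $g^{\ell,v}$ is generalised hyperbolic for $\mathbb P$-almost all $(\ell,v)$.
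\end{theorem}

\begin{theorem}[Optimality of the exponent $1/2$]\label{thm2}
Let $n\ge2$ and $0<\alpha<1/2$. For every Borel probability measure on the continuous pairs $(\ell,v)$ there is a $C^\alpha$ metric $g$ such that, almost surely, some smooth data at $t=0$ have no finite energy solution on $(M,g^{\ell,v})$.
\end{theorem}

\begin{remark}
In the coordinates $(s,y)$ the components of $g^{\ell,v}$ are those of $g$, evaluated at $X_s+(0,y)$. So the perturbed space-time is of class $C^\alpha$ in case (a) as well.

In case (b) it is $C^\alpha$-close to $g$ in the original coordinates, and this gives the title its meaning. The $C^\alpha$ fields $\Theta$ of lower triangular matrices with positive diagonal form a group, and $\Theta\mapsto\Theta^T\diag(-1,1,\dots,1)\Theta$ identifies this group with the set of all $C^\alpha$ metrics. The passage from $g$ to $g^{\ell,v}$ is right multiplication by $\left(\begin{smallmatrix}\ell&0\\v&1\end{smallmatrix}\right)$. Theorem~\ref{thm1} thus says that a single probability measure vanishes on every left translate of the set of metrics that are not generalised hyperbolic. This is the one-sided version, for a non-abelian group, of the null sets of Christensen~\cite{Chr} and of Hunt, Sauer and Yorke~\cite{HSY}. In particular, generalised hyperbolic metrics are dense in the $C^\alpha$ norm, which log-Lipschitz metrics are not.
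\end{remark}

The measure $\mathbb P$ is the law of~\eqref{lv} for an admissible pair with $H>H_0$; in case (b) we may assume $\alpha=0.995$. After truncation at frequency $\Lambda$, equation~\eqref{shaken} will take the form $\dot\psi=(\cA+V)\psi$, where $\cA$ is skew-adjoint and $V$ has size about $\Lambda^{1-\alpha}$. Gronwall's lemma only bounds the propagator by $\exp(C\sup\|V\|)$. Our task is to improve this to $\Lambda^{o(1)}$.

\section{Energy integrals}\label{int}

In Sections~\ref{int}--\ref{aux} the number $\Lambda$ is large and
\[
p=\log\Lambda .
\]
Implicit constants do not depend on $\Lambda$, on any frequency or level, or on the random variables.

An \emph{observable} is a smooth $2\times2$ matrix symbol $B(X,\xi)$ that has compact support in $\xi$ and is a trigonometric polynomial of bounded degree in $x$. It is \emph{supported in} $\Omega$ if $B=1_\Omega(D)B1_\Omega(D)$. We write $\Omega_\lambda(c)=\{\lambda/c\le|\xi|\le c\lambda\}$. Let $\|B\|$ be the supremum over $t$ of the operator norm on $L^2(\R^n)$. By the Bloch decomposition it dominates the norm of $B(X)$ on $L^2(\T^n)$.

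Translations in $X$ and in $\xi$ are isometric automorphisms of the algebra of observables. Hence $\pa$ and $\pa_\xi$ are derivations, and the usual inequalities of Bernstein, Taylor and Landau--Kolmogorov hold for $\|\cdot\|$. If each $B^\lambda$ is supported in $\Omega_\lambda(16)$, then $\|\sum B^\lambda\|\lesssim\sup\|B^\lambda\|$ by almost orthogonality.

Fix a diagonal, skew-adjoint observable $\cA$, supported in $|\xi|\le32\Lambda$ and bounded in $\Psi^1_\alpha$ uniformly in $\Lambda$. Put $\cA_\kappa=P_\kappa\cA$, $\cA_{\le\mu}=P_{\le\mu}\cA$ and $\cA_{>\mu}=\cA-\cA_{\le\mu}$. These are skew-adjoint, and $\cA_{>\mu}=0$ for $\mu\ge\Lambda$. Let $R$ be the unitary solution of $\dot R=\cA(X_s)R$, $R(0)=1$, on $L^2(\T^n;\mathbb C^2)$.

\begin{definition}[Energy integrals]
For a bounded measurable family $V(s)$ of random observables and an interval $I\subset[0,16]$ put
\[
Y_I(V)=\int_IR(s)^*\,V(s,X_s)\,R(s)\,ds,\qquad
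\br V=\sup_I|I|^{-1/2}\big(\mathbb E\|Y_I(V)\|^p\big)^{1/p}.
\]
\end{definition}

Clearly $\br V\lesssim\sup\|V\|$. If $F$ is Lipschitz in $s$ on $I$, then
\begin{equation}\label{total}
Y_I(\cD F)=R^*F(s,X_s)R\,\Big|_{\pa I},\qquad\cD F:=\pa_sF+(e_0+b)\cdot\pa F+[F,\cA].
\end{equation}
The boundary terms that arise in this way will be summed by the next lemma.

\begin{lemma}[Forward and backward martingales]\label{mart}
Let $[s_m,s_{m+1}]$ run through $L$ cells of level $j$ in $[0,16]$. Let $K_m$, $K_m'$ be observables of norm at most one, supported in $|\xi|\le16\Lambda\mu_j^2$, which depend only on the signs of levels other than $j$. Then
\[
\Big(\mathbb E\Big\|\sum_mr_{j,m}\Big(R^*K'_m(X_s)R\big|_{s_{m+1}}-R^*K_m(X_s)R\big|_{s_m}\Big)\Big\|^p\Big)^{1/p}\lesssim\mu_j^{2n/p}\sqrt{pL}.
\]
\end{lemma}

\begin{proof}
Let $\mathfrak S_p$ be the Schatten class and $\mathcal X=L^p(\T;\mathfrak S_p)$, with normalised measure. For $p\ge2$ the inequality of Ball, Carlen and Lieb~\cite{BCL} states that
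\[
\big(\tfrac12\|B+B'\|_p^p+\tfrac12\|B-B'\|_p^p\big)^{2/p}\le\|B\|_p^2+(p-1)\|B'\|_p^2 .
\]
Suppose that each $B_m$ depends only on the signs preceding $r_m$. Minkowski's inequality in $L^{p/2}$ and induction give
\begin{equation}\label{bcl}
\Big\|\sum r_mB_m\Big\|^2_{L^p(\mathbb P;\mathcal X)}\le(p-1)\sum\|B_m\|^2_{L^p(\mathbb P;\mathcal X)} .
\end{equation}

For $s\le s'$ define $(\Phi_{s,s'}B)(t)=R(s')^*B(X_{s'})R(s')$, where $X$ and $R$ are now started at time $s$ from $(t,0)$ and $1$. This map is a translation in $t$ followed by a $t$-dependent unitary conjugation, so it is an invertible isometry of $\mathcal X$. It depends only on the restriction of $b$ to $[s,s']$, and $\Phi_{s,s'}\Phi_{s',s''}=\Phi_{s,s''}$.

Condition on all levels other than $j$. Since $t_*$ is uniform, it suffices to estimate in $L^p(\mathbb P;\mathcal X)$ the sums
\[
\sum r_{j,m}\Phi_{0,s_m}K_m\qquad\text{and}\qquad
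\sum r_{j,m}\Phi_{0,s_{m+1}}K'_m=\Phi_{0,16}\sum r_{j,m}\Phi_{s_{m+1},16}^{-1}K'_m .
\]
Inequality~\eqref{bcl} applies to the first sum. It applies to the second after we discard the isometry $\Phi_{0,16}$ and reverse the order of the signs. Finally, $K_m$ and $K'_m$ have rank $O((\Lambda\mu_j^2)^n)$ on the torus, and $\Lambda^{1/p}=e$.
\end{proof}

We shall measure the regularity of observables in operator norm, as in Beals' characterisation of pseudodifferential operators~\cite{Be}. The tool for this is a version of the operator Bernstein inequality (compare~\cite{Pe}).

\begin{lemma}[Commutators]\label{comm}
Let $c$ be a scalar symbol that vanishes for $|\xi|\ge C\lambda$ and satisfies $|\pa_\xi^lc|\lesssim M\lambda^{-l}$. Then $\|c\|\lesssim M$. If, moreover, its frequencies in $x$ are $O(\kappa)$, then for every observable $B$
\[
\|[c,B]\|\lesssim M\big(\kappa\|\pa_\xi B\|+\lambda^{-1}\|\pa B\|\big).
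\]
The same holds if $c$ and $B$ are both diagonal.
\end{lemma}

\begin{proof}
Write $c=\int f_y(X)e^{\ii y\cdot D/\lambda}dy$ with $\|f_y\|_\infty\lesssim M\la y\ra^{-n-2}$. This gives the first claim, and $\|[e^{\ii y\cdot D/\lambda},B]\|\lesssim|y|\lambda^{-1}\|\pa B\|$. It remains to show that $\|[f,B]\|\lesssim\kappa\|f\|_\infty\|\pa_\xi B\|$ if $f$ has frequencies $O(\kappa)$. By scaling on $\R^n$ we may take $\kappa=\|f\|_\infty=1$. With $z=x-x'$ we have $f(x)-f(x')=z\cdot\Gamma(x,x')$, where
\[
\Gamma(x,x')=\big(f(x)-f(x')\big)(1-\chi(z))\frac z{|z|^2}+\chi(z)\int_0^1\nabla f(x'+\vartheta z)\,d\vartheta .
\]
The function $(1-\chi(z))z/|z|^2$ has an integrable Fourier transform. The Fourier transform in $z$ of the last term decays rapidly, uniformly in $x'$. So $\Gamma$ is an absolutely convergent superposition of products of bounded functions of $x$ and of $x'$. Multiplying a kernel by $\Gamma$ is therefore bounded in operator norm. The kernel of $\pa_\xi B$ is $-\ii z$ times that of $B$, and the claim follows.
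\end{proof}

Each step of our induction uses up derivatives. We restore them with a smoothing operator. Let $\mu=\mu_j\ge p$ and $\lambda_0=\mu^{2-\gamma}$, and let $\lambda$ run through the numbers $2^m\lambda_0\le\Lambda\mu^2$, $m\ge0$. Put $\chi_{\lambda_0}(\xi)=\chi(\xi/\lambda_0)$, and $\chi_\lambda(\xi)=\chi(\xi/\lambda)-\chi(2\xi/\lambda)$ for $\lambda>\lambda_0$. Let $M_\lambda$ be convolution in $\xi$ with the inverse Fourier transform of $\chi$, rescaled to width $\lambda/\mu^{1-\gamma}$ and integral one. All higher moments of this kernel vanish. Define
\[
S_jB=\chi_{\lambda_0}(D)P_{\le\mu}B+\sum_{\lambda>\lambda_0}\chi_\lambda(D)\,M_\lambda P_{\le\mu}\diag B .
\]

\begin{definition}[Atoms]
Let $\kappa\ge p$. A \emph{$\kappa$-atom of size $M$} is an observable $B=B^0+\sum_{1\le\lambda\le\Lambda\kappa^2}B^\lambda$ with the following properties. The term $B^0$ is supported in $|\xi|\le16\kappa^{2-\gamma}$, each $B^\lambda$ is diagonal and supported in $\Omega_\lambda(16)$, and
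\[
\|\pa^kB^0\|\lesssim M\kappa^k,\qquad\|\pa^k\pa_\xi^lB^\lambda\|\lesssim M\kappa^k(\kappa^{1-\gamma}/\lambda)^l .
\]
\end{definition}

\begin{lemma}\label{repro}
If $B$ is a $\kappa$-atom of size one and $\mu=\mu_j\ge\kappa^{1+\epsilon}$, then $\|B\|\lesssim1$, and both $B-S_jB$ and $\pa(B-S_jB)$ have norm $O(\mu^{-\infty})$.
\end{lemma}

\begin{proof}
The first claim is almost orthogonality. For the second, note that the $\chi_\lambda$ sum to one on the support of $B$. There are $O(\log^2(\Lambda\mu^2))=O(\mu^2)$ pairs of a cut-off $\chi_\lambda$ and a piece of $B$, so we may treat each pair separately. The operator $P_{\le\mu}$ changes each piece by $O(\mu^{-\infty})$. Let $\lambda>\lambda_0$. If $\lambda'\ge\lambda/64$, then $M_\lambda$ changes $P_{\le\mu}B^{\lambda'}$ by $O(\mu^{-\infty})$, by Taylor's formula. All other pieces, including $B^0$, are supported in $|\xi|\le\lambda/4$. They are annihilated by $\chi_\lambda(D)$ unless translated in $\xi$ by at least $\lambda/4$, and the kernel of $M_\lambda$ has mass $O(\mu^{-\infty})$ there. The same argument applies to the atom $\pa B$.
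\end{proof}

\section{Energy estimates}\label{est}

In this section the series for $b$ is cut off at a level $j_*$, which is large in terms of $\Lambda$. No constant depends on $j_*$. When we say that an object depends only on certain levels, we mean that it is a function of the signs of these levels.

\begin{proposition}\label{core}
Let $\Lambda$ be sufficiently large, $j\le j_*$ and $\mu_j\ge p$. Let $B(s)$ and $G(s)$ be observables of norm at most one that depend only on the levels below $j$. Then
\[
\br{\,\pa_{i(j)}S_jB+r_j\,\tau_j^{-1-H}S_jG\,}\le\sqrt p\,\mu_j^\sigma .
\]
\end{proposition}

Thus a derivative at frequency $\mu$ costs $\mu^\sigma$ instead of $\mu$. Since $\sigma<\alpha$, the regularity of the metric can pay for it. We first record the form in which the proposition is used.

\begin{corollary}\label{cor}
Let $B(s)$ be a $\kappa$-atom of size $M$ that depends only on the levels with $\mu_j<\kappa^{1+\epsilon}$. Then, for $0\le i\le n$,
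\begin{equation}\label{odd}
\sum_{\mu_j\ge\kappa^{1+\epsilon}}\br{b^i_jB}\lesssim\sqrt p\,M\kappa^{\sigma-\gamma(1+2H)}\le\sqrt p\,M\kappa^{\sigma-1}.
\end{equation}
If $\kappa^{(1+\epsilon)^{n+2}}\le\mu_{j_*}$ and $f$ is one of $1,b^0,\dots,b^n$, then
\begin{equation}\label{grad}
\br{f\,\pa_iB}\lesssim\sqrt p\,M\kappa^{\sigma'} .
\end{equation}
\end{corollary}

\begin{proof}
By Lemma~\ref{repro} we may replace $B$ by $S_jB$ whenever $\mu_j\ge\kappa^{1+\epsilon}$. The proposition then gives $\br{b^i_jB}\lesssim\sqrt pM\tau_j^{1+2H}\mu_j^\sigma$. This sums to~\eqref{odd} by (P4). For $f=1$, use the first level with $\mu_j\ge\kappa^{1+\epsilon}$ and $i(j)=i$. It satisfies $\mu_j^\sigma\le\kappa^{\sigma'}$. If $f$ is a component of $b$, absorb its levels with $\mu_j<\kappa^{1+\epsilon}$ into $B$, and apply~\eqref{odd} to the atom $\pa_iB$ for the others.
\end{proof}

This argument uses the proposition only at levels with $\mu_j\ge\kappa^{1+\epsilon}$. So in a downward induction on $j$ the corollary is available for all $\kappa\ge\mu_j$.

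We now fix $j$ and drop it from $\mu$, $\tau$, $r$, $\phi$ and $i$. Put
\[
\nu=\mu^\theta,\qquad d=\tau^{1+H},\qquad\eta=\nu^{2-\alpha}\tau^2 .
\]
Recall that $\lambda_0=\mu^2\tau$. By (P2), (P4) and $\gamma<1$, each of
\begin{equation}\label{small}
\eta,\qquad\nu d,\qquad\nu/\lambda_0,\qquad(\mu\tau)^{-1}
\end{equation}
is a negative power of $\mu$. We split $\cD$ by setting
\begin{align}
\cD_0F&=\pa_sF+(e_0+b_{<j})\cdot\pa F+[F,\cA_{\le\mu}],\nonumber\\
\cD_1F&=\cD_0F+r\tau^H\phi\,\pa_iF+P_{\le\nu}[F,\cA_{>\mu}],\nonumber\\
\cD F&=\cD_1F+b_{>j}\cdot\pa F+\sum_{\kappa=2\nu,4\nu,\dots}P_\kappa[F,\cA_{>\mu}].\label{split}
\end{align}
The plan is to invert $\cD_1$ on each cell and to hand the other terms to the higher levels.

We work with one term $\lambda$ of $S_j$ at a time. For $\lambda=\lambda_0$, the symbol $\Omega_\lambda(c)$ now stands for the ball $|\xi|\le c\lambda_0$. For $\rho\in\{\mu,\nu\}$, write $B\in\cO_\rho(M)$ if, uniformly in $s$,
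\[
\|\pa^k\pa_\xi^lB\|\lesssim M\rho^k(\rho\tau/\lambda)^l .
\]
For $\lambda>\lambda_0$ we require $B$ to be diagonal. For $\lambda=\lambda_0$ we impose only the conditions with $l=0$, here and below. The terms of $S_jB$ and $S_jG$ lie in $\cO_\mu(1)$ and are supported in $\Omega_\lambda(4)$.

While working with the term $\lambda$, we multiply $\cA$ on both sides by a smooth frequency cut-off that equals one on $\Omega_\lambda(16)$ and is supported in $\Omega_\lambda(32)$. This does not change its commutators with observables supported in $\Omega_\lambda(8)$. Lemma~\ref{comm} then applies to $\cA_\kappa$ with $M=\lambda\kappa^{-\alpha}$.

\begin{lemma}\label{ests}
Let $B\in\cO_\rho(1)$ and $\kappa\ge\nu$. Then
\begin{align}
\|[B,\pa\cA_{\le\mu}]\|&\lesssim\rho\tau\mu^{2-\alpha},\label{low}\\
\|\pa^k\pa_\xi^lP_{\le\kappa}[B,\cA_{>\mu}]\|&\lesssim\rho\tau\,\kappa^{1-\alpha+k}(\rho\tau/\lambda)^l.\label{high}
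\end{align}
Moreover, on a cell the solution operator of $\cD_0B=0$ and its inverse preserve $\cO_\rho(1)$.
\end{lemma}

\begin{proof}
For every $\kappa'$ we have
\[
\|[B,\cA_{\kappa'}]\|\lesssim\kappa'^{-\alpha}\max(\kappa',\mu)\,\rho\tau .
\]
For $\lambda>\lambda_0$ this is Lemma~\ref{comm} together with $\mu\tau\ge1$. For $\lambda=\lambda_0$ it follows from $\|\cA_{\kappa'}\|\lesssim\kappa'^{-\alpha}\mu^2\tau$. A derivative $\pa$ on $\cA_{\kappa'}$ costs a factor $\kappa'$, and a derivative $\pa_\xi$ on the commutator costs $\rho\tau/\lambda$. Summation gives~\eqref{low}.

In~\eqref{high} let $\pa^k$ fall on the kernel of $P_{\le\kappa}$. The terms with $\kappa'\le16\kappa$ sum to the stated bound. If $\kappa'>16\kappa$, only $(1-P_{\le\kappa'/8})B$ contributes. This lies in $\cO_\rho((\rho/\kappa')^m)$ for every $m$, so these terms obey the same bound.

The solution operator of $\cD_0$ consists of a translation and a unitary conjugation. It is therefore an isometry, and it preserves diagonality. Let $\nabla=(\rho^{-1}\pa,\ \lambda(\rho\tau)^{-1}\pa_\xi)$. If $\cD_0B=0$, then $\cD_0\nabla^mB$ is a sum of terms $[\nabla^{m-m'}B,\nabla^{m'}\cA_{\kappa'}]$ with $m'\ge1$ and $\kappa'\le\mu$. For $\lambda>\lambda_0$, Lemma~\ref{comm} bounds such a term by a constant times
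\[
\tau^{-1}\kappa'^{-\alpha}(1+\kappa'\tau)^2\,\|\nabla^{m-m'+1}B\| .
\]
For $\lambda=\lambda_0$ the bound is $\kappa'^{1-\alpha}\mu\tau\|\nabla^{m-m'}B\|$. In both cases the coefficients sum to $O(\tau^{-1})$, because $\mu^{2-\alpha}\tau^2\le1$. Only derivatives of order at most $m$ occur, and a cell has length $\tau$. Gronwall's lemma finishes the proof.
\end{proof}

\begin{lemma}[The cell problem]\label{cell}
Let $B,G$ be as in Proposition~\ref{core}. There is a family $F=F'+F''$, Lipschitz in $s$ on each cell and depending only on the levels up to $j$, with the following properties.
\begin{enumerate}
\item[(i)] $F'$ and $F''$ are sums over $\lambda$ of terms supported in $\Omega_\lambda(8)$. These terms lie in $\cO_\mu(\tau^{-H})$ and in $\cO_\nu(\tau^{-H}\eta\mu/\nu)$, respectively.
\item[(ii)] At each end of a cell, $F$ equals $r$ times an observable that depends only on the levels below $j$.
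\item[(iii)] $\|\cD_1F-\pa_iS_jB-rd^{-1}S_jG\|\lesssim\mu\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By almost orthogonality it suffices to treat one $\lambda$. We work on one cell $[s_0,s_0+\tau]$.

\emph{An approximate solution.} For the moment let $B,G$ be any elements of $\cO_\rho(M)$ that depend only on the levels below $j$. We solve
\[
\cD_0K=\tau^{-1}G,\qquad\cD_0C=B-\phi K,\qquad C(s_0)=C(s_0+\tau)=0 .
\]
To do so, let $\mathcal T(s)$ be the solution operator of $\cD_0$ from $s_0$ to $s$, and let $K_1$ solve the first equation with $K_1(s_0)=0$. Since $\phi$ has mean one on the cell, both conditions on $C$ can be met by taking
\[
K=K_1+\mathcal T(s)\,\frac1\tau\int_{s_0}^{s_0+\tau}\mathcal T^{-1}(B-\phi K_1)\,ds' .
\]
By Lemma~\ref{ests}, $K\in\cO_\rho(M)$ and $C\in\cO_\rho(\tau M)$. Put
\[
F=\pa_iC+r\tau^{-H}K .
\]
Then (ii) holds, and $F\in\cO_\rho(\tau^{-H}M)$ because $\rho d\le1$.

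We have $\cD_0\pa_iC=\pa_iB-\phi\,\pa_iK-[C,\pa_i\cA_{\le\mu}]$. Since $r^2=1$, the term $r\tau^H\phi\,\pa_iF$ cancels $-\phi\,\pa_iK$. Hence
\[
\cD_1F=\pa_iB+rd^{-1}G+E+rd^{-1}G',
\]
where
\[
E=P_{\le\nu}[\pa_iC,\cA_{>\mu}]-[C,\pa_i\cA_{\le\mu}],\qquad
G'=d\tau^H\phi\,\pa_i^2C+\tau P_{\le\nu}[K,\cA_{>\mu}] .
\]
By~\eqref{low} and~\eqref{high},
\[
\|E\|\lesssim M\eta\rho^2/\nu,\qquad G'\in\cO_\rho\big((\rho d)^2M\big)+\cO_\nu(M\eta\rho/\nu).
\]

\emph{Iteration.} Start from the terms of $S_jB$ and $S_jG$, for which $\rho=\mu$ and $M=1$. The remainder $G'$ depends only on the levels below $j$. So we may repeat the construction, which is linear, with $(0,-G')$ in place of $(B,G)$. With $\epsilon_*=(\nu d)^2+\eta$, the $m$th remainder lies in
\[
\cO_\mu(\epsilon_*^m)+\cO_\nu(\epsilon_*^{m-1}\eta\mu/\nu).
\]
By~\eqref{small} it is $O(d)$ after a fixed number of steps. All the errors $E$ are $O(\mu\eta)$. The sum of the successive $F$ therefore has all the required properties, except for its support.

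\emph{The support.} Call an observable \emph{concentrated} if it differs by $O(\mu^{-\infty})$ from its product on both sides with $\zeta(D/\lambda)$, whenever $\zeta$ is a fixed smooth cut-off such that $\zeta(\xi/\lambda)=1$ near $\Omega_\lambda(4)$. All observables in the construction lie in $\cO_\nu(\mu^C)$. By interpolation, the difference then lies in $\cO_\nu(\mu^{-m})$ for every $m$.

It follows that $\pa$ preserves concentration. So do the commutators occurring in $\cD_1$. Indeed, by the proof of Lemma~\ref{ests} they lose at most a power of $\mu$ in these classes. For small $c>0$, the $\cA_{\kappa'}$ with $\kappa'\le\nu\mu^c$ shift frequencies by $o(\lambda)$, and the others contribute $O(\mu^{-\infty})$.

The operators $\mathcal T^{\pm1}$ preserve concentration too. Let $R_0$ be the unitary flow of $\cA_{\le\mu}$ along a path, over part of a cell. Let $\zeta_0,\zeta_1,\dots$ be frequency cut-offs at scale $\lambda$, each equal to one near the support of its predecessor. For large $\mu$ we have $[\zeta_m,\cA_{\le\mu}]\zeta_{m-1}=0$, and $\|[\zeta_m,\cA_{\le\mu}]\|\lesssim\mu^{1-\alpha}$ by Lemma~\ref{comm}. Duhamel's formula and induction give
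\[
\|(1-\zeta_m)R_0\zeta_0\|\lesssim(\tau\mu^{1-\alpha})^m\le\eta^m ,
\]
and likewise for $R_0^*$.

Hence $F$ is concentrated, and by the equations for $K$ and $C$ so is $\pa_sF$. Multiplying $F'$ and $F''$ on both sides by a cut-off supported in $\Omega_\lambda(8)$ therefore changes $\cD_1F$ by $O(\mu^{-\infty})$. This gives (i) and preserves (ii) and (iii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{core}]
We argue by downward induction on $j$. Let $V=\pa_iS_jB+rd^{-1}S_jG$, and let $I$ be an interval. Since $\|V\|\lesssim d^{-1}$, the two incomplete cells in $I$ contribute at most $Cd^{-1}\min(\tau,|I|)\le C\tau^{-H-1/2}|I|^{1/2}$ to $Y_I(V)$. On the complete cells, Lemma~\ref{cell} and~\eqref{split} give
\[
V=\cD F-b_{>j}\cdot\pa F'-\sum_{\kappa>\nu}P_\kappa[F,\cA_{>\mu}]+O(\mu\eta).
\]
Here the error includes $b_{>j}\cdot\pa F''$, as $|b_{>j}|\lesssim\tau^H$. We estimate the three main terms.

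By~\eqref{total}, property (ii) and Lemma~\ref{mart}, the term $\cD F$ contributes at most
\[
C\mu^{2n/p}\tau^{-H}\sqrt{p|I|/\tau}
\]
in $L^p(\mathbb P)$.

Next, $\pa F'$ is a $\mu$-atom of size $\mu\tau^{-H}$. So~\eqref{odd} gives $\br{b_{>j}\cdot\pa F'}\lesssim\sqrt p\,(\mu d)\mu^\sigma$. For $j=j_*$ this term is absent.

The sum over $\kappa$ vanishes unless $\mu<\Lambda$. In that case each derivative of $[F,\cA_{>\mu}]$ costs at most $\Lambda^2$, so the terms with $\kappa>\Lambda^3$ add up to $O(1)$. For the other terms write
\[
P_\kappa=\sum_{k=0}^n\pa_k\big(\pa_k\Delta_X^{-1}P_\kappa\big).
\]
By~\eqref{high}, $P_\kappa[F',\cA_{>\mu}]$ is then a sum of derivatives of $\kappa$-atoms of size $\mu\tau^{1-H}\kappa^{-\alpha}$. Likewise $P_\kappa[F'',\cA_{>\mu}]$ is a sum of derivatives of $\max(\kappa,\nu_*)$-atoms of size $\eta\mu\tau^{1-H}\kappa^{-\alpha}$, where $\nu_*^{1-\gamma}=\nu\tau$. These scales are bounded by a fixed power of $\Lambda$, so~\eqref{grad} applies when $j_*$ is large. We have $\nu_*/\nu=\mu^{\gamma(\theta-1)/(1-\gamma)}$ and $\eta\le\mu^{\sigma-1}$. Hence $\eta(\nu_*/\nu)^{\sigma'}\le1$ by (P5), and
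\[
\sum_{\nu<\kappa\le\Lambda^3}\br{P_\kappa[F,\cA_{>\mu}]}\lesssim\sqrt p\,\mu\tau^{1-H}\sum_{\kappa>\nu}\kappa^{\sigma'-\alpha}\lesssim\sqrt p\,\mu\tau^{1-H}\nu^{\sigma'-\alpha}.
\]

Altogether,
\[
\br V\le C\sqrt p\,\Big(\mu^{2n/p}\tau^{-H-1/2}+\mu\eta+\mu\tau^{1-H}\nu^{\sigma'-\alpha}+(\mu d)\mu^\sigma\Big).
\]
By (P1), (P2), (P3) and (P4), in this order, the four terms are at most $\mu^{\sigma-c}$ for a fixed $c>0$ and large $p$. The constant $C$ is the same at every level, because the induction hypothesis has constant one. Since $\mu\ge\log\Lambda$, we have $4C\mu^{-c}\le1$ for large $\Lambda$. This closes the induction.
\end{proof}

\section{Auxiliary estimates}\label{aux}

We now show that the wave equation has the form $\dot\psi=(\cA+V)\psi$, and that Corollary~\ref{cor} controls $V$.

Fix $0<\delta<\alpha-\sigma'$ and $q\in\{-\delta,1+\delta\}$. Let $\Lambda'\le\Lambda$ be large, and let $\cL_{\Lambda'}$ be the operator~\eqref{wave} with the coefficients $P_{\le\Lambda'}(a,\beta,A)$. In this section we call these coefficients $a,\beta,A$ again. Their $C^\alpha$ norms and positivity constants are uniform in $\Lambda'$. Since they are smooth, all operators below are ordinary pseudodifferential operators with periodic symbols. Their Sobolev bounds pass from $\R^n$ to $\T^n$, and frequency cut-offs turn them into observables.

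Put
\[
z=\big(1+A(\xi,\xi)/a\big)^{1/2},\qquad\omega_\pm=\beta\cdot\xi\pm a\cdot z,\qquad Z=\tfrac12(T_z+T_z^*)+\ii .
\]
The operator $Z-\ii$ is symmetric and elliptic, hence self-adjoint, so $\|Z^{-1}\|\le1$. By Lemma~\ref{calc}, $K=ZT_{1/z}-1$ and $T_{1/z}Z-1$ lie in $\cR^{-1}$. Elliptic regularity and duality show that $Z^{-1}$ has order $-1$, uniformly in $\Lambda'$. Moreover,
\[
Z^{-1}=T_{1/z}-T_{1/z}K+Z^{-1}K^2\in T_{1/z}+\cR^{-2}.
\]
Thus
\[
Q=\la D\ra^{q-1}\begin{pmatrix}Z&-\ii\\Z&\ii\end{pmatrix}
\]
is an isomorphism from $\cH^r$ to $H^{r-q}\times H^{r-q}$ for all $r$, with uniform bounds. Each derivative $\pa$ raises the order of $Q$ or $Q^{-1}$ by at most one.

If $\pa_sU=\cL_{\Lambda'}(X_s)U$, then $\psi=Q(X_s)U$ solves $\dot\psi=(\cA^\infty+V^\infty)(s,X_s)\psi$, where we define
\[
\cA^\infty=\tfrac\ii2\diag\big(T_{\omega_\pm}+T_{\omega_\pm}^*\big),\qquad
V^\infty=Q\cL_{\Lambda'}Q^{-1}+(e_0+b)\cdot(\pa Q)Q^{-1}-\cA^\infty .
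\]
With $\Pi=\chi(D/\Lambda)$ and $\Pi'=\chi(D/16\Lambda)$, put
\[
\cA=\Pi'\cA^\infty\Pi',\qquad V=\Pi V^\infty\Pi .
\]
Then $\cA$ satisfies the assumptions of Section~\ref{int}. In terms of $U$, the truncated equation $\dot\psi=(\cA+V)\psi$ has the generator
\[
\cL^q_{\Lambda',\Lambda}=\cL_{\Lambda'}+Q^{-1}(\cA+V-\cA^\infty-V^\infty)Q .
\]
Since $\cL_{\Lambda'}$ maps $\cH^1$ to $\cH^0$, the operators $\cA^\infty$ and $V^\infty$ are uniformly bounded from $H^{1-q}$ to $H^{-q}$. Hence
\begin{equation}\label{consist}
\|\cL^q_{\Lambda',\Lambda}-\cL_{\Lambda'}\|_{\cH^{1+\delta}\to\cH^{-\delta}}\lesssim\Lambda^{-\delta}.
\end{equation}

\begin{lemma}\label{decomp}
There is $c>0$ such that $V=E+\sum_{\kappa\ge p}V_\kappa$ with
\[
\|E\|\lesssim\sqrt p,\qquad\|V_\kappa\|\lesssim\kappa,\qquad\br{V_\kappa}\lesssim\sqrt p\,\kappa^{-c}.
\]
\end{lemma}

\begin{proof}
Let $\cL^\sharp$ be obtained from $\cL_{\Lambda'}$ by replacing $a,\beta,A$ with $T_a,T_\beta,T_A$. By Lemma~\ref{calc} and a multiplication of principal symbols, $Q\cL^\sharp Q^{-1}-\cA^\infty\in\cR^0$. Also $(\pa Q)Q^{-1}\in\cR^0$. So, up to a bounded operator, $V$ is the sum of $\Pi Q(\cL_{\Lambda'}-\cL^\sharp)Q^{-1}\Pi$ and finitely many terms $fw$. Here $f\in\{1,b^0,\dots,b^n\}$, and $w\in\Psi^0_{\alpha-1}$ is a deterministic matrix supported in $|\xi|\le2\Lambda$.

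We split each term into dyadic pieces, indexed by $\kappa\lesssim\Lambda$, of norm $O(\kappa^{1+\delta-\alpha})$. The pieces with $\kappa<p$ go into $E$, since $1+\delta-\alpha<1/2$. To estimate the others we may cut off the noise at a level $j_*$, and then let $j_*\to\infty$ by Fatou's lemma.

\emph{The diagonal part of $w$.} Here the pieces are $fP_\kappa w$. Each $P_\kappa w$ is a sum of derivatives of $\kappa$-atoms of size $\kappa^{-\alpha}$. So~\eqref{grad} gives the bound $\sqrt p\,\kappa^{\sigma'-\alpha}$.

\emph{The remainder $\cL_{\Lambda'}-\cL^\sharp$.} The operator $P_\kappa(\cL_{\Lambda'}-\cL^\sharp)$ is supported in $|\xi|\lesssim\kappa$ and has norm $O(\kappa^{-\alpha})$ from $\cH^1$ to $\cH^0$. Its norm on $\cH^q$ is therefore $O(\kappa^{1+\delta-\alpha})$. Write it as $\sum_i\pa_i\mathcal K_i$ by applying $\pa_i\Delta_X^{-1}$, and put $B_i=Q\mathcal K_iQ^{-1}$. The mapping properties of $Q^{\pm1}$ give, for all $k,m\ge0$,
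\[
\|\la D/\kappa\ra^m(\pa^kB_i)\la D/\kappa\ra^m\|\lesssim\kappa^{k+\delta-\alpha}.
\]
Cutting $\Pi B_i\Pi$ off at frequency $\kappa^{2-\gamma}$ thus changes it and its derivatives by $O(\kappa^{-\infty})$, and produces a $\kappa$-atom of size $\kappa^{\delta-\alpha}$. Finally,
\[
Q(\pa_i\mathcal K_i)Q^{-1}=\pa_iB_i-[(\pa_iQ)Q^{-1},B_i].
\]
The commutator is $O(\kappa^{1+\delta-2\alpha})$, because $(\pa_iQ)Q^{-1}$ has order $1-\alpha$. By~\eqref{grad} the first term contributes $\sqrt p\,\kappa^{\sigma'+\delta-\alpha}$. Both exponents are negative.

\emph{The off-diagonal part of $w$.} We treat the upper entry; the lower one is similar. This time the pieces $w_\kappa$ are obtained by localising to $|\xi|\sim\kappa$. They satisfy $|\pa^k\pa_\xi^lw_\kappa|\lesssim\kappa^{1-\alpha+k-l}$. Write $f=f_<+f_>$, where $f_>$ contains the levels with $\mu_j\ge\kappa^{1+\epsilon}$. By~\eqref{odd}, $\br{f_>w_\kappa}\lesssim\sqrt p\,\kappa^{\sigma-\alpha}$.

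For $f_<$ we use the gap between the two characteristic frequencies. The symbol $\omega=\ii(\omega_--\omega_+)$ is elliptic of degree one, while $|\pa_s^mf_<|\lesssim\kappa^{m\gamma(1+\epsilon)}$ and $\gamma(1+\epsilon)<1$. Let $C$ be the observable whose only entry is the upper off-diagonal one,
\[
c=\sum_{m<m_0}(-1)^m(\pa_s^mf_<)\;T_{\omega^{-m-1}}\cdot w_\kappa .
\]
Then $|\pa^k\pa_\xi^lc|\lesssim\kappa^{-\alpha+k-l}$. For $m_0$ large the sum telescopes to give
\[
\pa_sc+\omega\cdot c=f_<w_\kappa+O(\kappa^{1-2\alpha}).
\]
Here and in the next lines the errors obey the corresponding bounds on $\xi$-derivatives, so they hold in operator norm by Lemma~\ref{comm}.

Let $\cA_\pm$ be the entries of $\cA$. On the frequencies concerned, their symbols are $\ii\omega_\pm+O(\kappa^{1-\alpha})$. By~\eqref{comp}, $c\cA_--c\cdot\cA_-=O(\kappa^{1-2\alpha})$. In the same formula for $\cA_+c-\cA_+\cdot c$ we move $\pa_x$ in front of the integral. The term in which it falls on the kernel is $O(\kappa^{1-2\alpha})$. What remains is $\sum_i\pa_ic_i$, where the $c_i$ obey the same estimates as $c$. Consequently,
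\[
f_<w_\kappa=\cD C-(e_0+b)\cdot\pa C+\sum_i\pa_iC_i+O(\kappa^{1-2\alpha}).
\]
Here $C$ and the $C_i$ are $\kappa$-atoms of size $\kappa^{-\alpha}$ that depend only on the levels with $\mu_j<\kappa^{1+\epsilon}$. The two middle terms are covered by~\eqref{grad}. For the first,~\eqref{total} gives
\[
\|Y_I(\cD C)\|\lesssim\min(\kappa^{-\alpha},\kappa^{1-\alpha}|I|)\le\kappa^{1/2-\alpha}|I|^{1/2}.\qedhere
\]
\end{proof}

\section{Proof of the main theorems}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{thm1}]
It suffices to consider a sequence of values $\delta\to0$, and hence a single small $\delta$.

\medskip\noindent\emph{Step 1: The truncated propagators.} Interpolate between the last two bounds of Lemma~\ref{decomp}, giving a small weight $\vartheta>0$ to the bound on $\|V_\kappa\|$. Summation over $\kappa$ yields
\[
\big(\mathbb E\|Y_I(V)\|^p\big)^{1/p}\lesssim\sqrt p\,|I|^{(1+\vartheta)/2}.
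\]
Let $\varsigma=\frac12+\frac\vartheta4$ and $W=\sup_I|I|^{-\varsigma}\|Y_I(V)\|$. Decomposing intervals into dyadic ones, we find for large $p$
\[
(\mathbb EW^p)^{1/p}\lesssim\sqrt p\sum_{m\ge0}2^{m(1/p-\vartheta/4)}\lesssim\sqrt p .
\]
So $W\le C\sqrt p$ outside an event of probability $e^{-p}=\Lambda^{-1}$.

If $\dot\psi=(\cA+V)\psi$, then $\Xi=R^*\psi$ solves $d\Xi=(dY)\Xi$, where $Y(s)=Y_{[0,s]}(V)$. Since $\varsigma>1/2$, Young's inequality for Stieltjes integrals (see~\cite{Ly}) bounds the H\"older seminorm of $\Xi$ on an interval $I$:
\[
[\Xi]_\varsigma\le W\sup_I\|\Xi\|+CW|I|^\varsigma[\Xi]_\varsigma .
\]
Thus $\|\Xi\|$ changes at most by a factor two on intervals of length $cW^{-1/\varsigma}$. Outside the exceptional event, the propagator between any two times is therefore bounded by
\[
2\exp\big(C(\log\Lambda)^{1/(2\varsigma)}\big)=\Lambda^{o(1)} .
\]
Let $\Lambda'\le\Lambda$ run through the large powers of two. For each $\Lambda$ there are $O(\log\Lambda)$ pairs $(\Lambda',q)$, so the Borel--Cantelli lemma applies. Almost surely, for every $\varepsilon>0$, the propagators of $\cL^q_{\Lambda',\Lambda}$ on $\cH^q$ are bounded by $C_\varepsilon\Lambda^\varepsilon$, with $C_\varepsilon$ independent of $\Lambda$, $\Lambda'$ and $q$. We fix such an outcome.

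\medskip\noindent\emph{Step 2: Existence.} Prescribe data of norm one in $\cH^{1+\delta}$ at some time, and let $U_{\Lambda',\Lambda}$ be the solution for the generator $\cL^{1+\delta}_{\Lambda',\Lambda}$. It is $O(\Lambda^\varepsilon)$ in $\cH^{1+\delta}$. Consider either of the differences
\[
U_{\Lambda',2\Lambda}-U_{\Lambda',\Lambda},\qquad U_{2\Lambda,2\Lambda}-U_{\Lambda,\Lambda}.
\]
It has zero data. By~\eqref{consist} and $\|\cL_{\Lambda}-\cL\|_{\cH^1\to\cH^0}\lesssim\Lambda^{-\alpha}$, it solves the corresponding equation for $q=-\delta$ with a source of size $O(\Lambda^{\varepsilon-\delta})$ in $\cH^{-\delta}$. So it is $O(\Lambda^{2\varepsilon-\delta})$ in $\cH^{-\delta}$. For small $\varepsilon$, interpolation shows that it is $O(\Lambda^{-c})$ in $\cH^1$ for some $c>0$, uniformly in $s$.

Hence $U_{\Lambda,\Lambda}$ converges in $C([0,16];\cH^1)$ to a limit $U$, whose norm is bounded independently of the data. By~\eqref{consist}, $U$ solves~\eqref{shaken}. This proves (E). In the same way $U_{\Lambda',\Lambda}$ converges, as $\Lambda\to\infty$, to a solution $U_{\Lambda'}$ for the generator $\cL_{\Lambda'}(X_s)$, and $U_{\Lambda'}\to U$.

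\medskip\noindent\emph{Step 3: Support of these solutions.} In the coordinates $(s,y)$, each $U_{\Lambda'}$ solves a wave equation with $C^1$ coefficients, and the characteristic cones converge uniformly to those of $g^{\ell,v}$. Let $\hat g$ be a smooth metric with strictly wider cones, for which the slices are still spacelike. By the classical domain of dependence theorem, $U_{\Lambda'}$ is supported, for large $\Lambda'$, in the $\hat g$-causal future and past of the support of the data. So is $U$. Now let $\hat g$ tend to $g^{\ell,v}$. By the Arzel\`a--Ascoli theorem and the convexity of the cones, $\hat g$-causal curves accumulate at $g^{\ell,v}$-causal curves (see~\cite{ChG}). So $U$ has the support property in (U).

\medskip\noindent\emph{Step 4: Uniqueness.} We return to the coordinates $(t,x)$. For two finite energy solutions, the pairing $\int(u\pi'-u'\pi)\,dx$ is absolutely continuous in $t$, because $U,U'\in L^2\cH^1\cap H^1\cH^0$. By~\eqref{wave} its derivative vanishes.

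Let $U$ be any finite energy solution, and let $(t_1,x_1)$ lie outside the closed set $J^+(K)\cup J^-(K)$. Let $U'$ be the solution from Step~2 with smooth data at $t_1$, supported close to $x_1$. By Step~3 the supports of $U'(t_0)$ and $U(t_0)$ are disjoint. The pairing therefore vanishes at $t_0$, and hence at $t_1$. As the data of $U'$ are arbitrary, $U(t_1)=0$ near $x_1$. This proves (U).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
We use parametric resonance, as in~\cite{CDS}, but choose the coefficient at random so that no lapse can detune it. Let $N=1$, $\beta=0$ and $h=\diag(1,e^{2\varphi(t)},1,\dots,1)$. Put $\lambda_m=2^{m^2}$, and divide $I_m=[2^{-m},2^{1-m}]$, $m\ge1$, into cells of length $1/\lambda_m$. Fix $0\le\varphi_0\in C_c^\infty(0,\frac12)$, not identically zero. On the cell that starts at $t'$ put
\[
\varphi(t)=\pm\lambda_m^{-\alpha}\varphi_0\big(\lambda_m(t-t')-y_0\big),\qquad y_0\in\{0,\tfrac12\},
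\]
choosing among the four possibilities uniformly and independently. With $\varphi(0)=0$, every such $\varphi$ lies in $C^\alpha$.

Fix $(\ell,v)$, and consider the mode $e^{\ii\lambda x^1}$ with $\lambda=\lfloor\lambda_m/\max\ell\rfloor$. The shift only contributes a phase. After its removal the mode solves the real system $\dot u=\ell e^{-\varphi}\pi$, $\dot\pi=-\ell\lambda^2e^\varphi u$. For a real solution put
\[
\zeta=e^{-\ii\lambda\int\ell}\big(\lambda e^{\varphi/2}u-\ii e^{-\varphi/2}\pi\big),\qquad\text{so that}\qquad
\dot\zeta=\tfrac12\dot\varphi\,e^{-2\ii\lambda\int\ell}\,\bar\zeta .
\]
A cell acts by $\zeta\mapsto\zeta'=c_1\zeta+c_2\bar\zeta$, where $|c_1|^2-|c_2|^2=1$ and
\[
c_1=1+O(\lambda_m^{-2\alpha}),\qquad c_2=\tfrac12\int\dot\varphi\,e^{-2\ii\lambda\int\ell}\,dt+O(\lambda_m^{-3\alpha}).
\]
Reversing the sign of $\varphi$ fixes $c_1$ and reverses $c_2$. The mean of $\log|\zeta'/\zeta|^2$ over the two signs is therefore
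\[
\tfrac12\log\big(1+4|c_1c_2|^2\sin^2\arg(c_1\bar c_2\zeta^2)\big).
\]
Since $\ell$ is uniformly continuous and $\varphi_0\ge0$, we have $|c_2|\sim\lambda_m^{-\alpha}$ for large $m$. The arguments of $c_2$ for the two values of $y_0$ differ by $\ell(t')/\max\ell+o(1)$, which stays away from $\pi\mathbb Z$. So each increment of $\log|\zeta|$ has conditional mean at least $c\lambda_m^{-2\alpha}$, and its size is $O(\lambda_m^{-\alpha})$.

By Azuma's inequality, $|\zeta|$ grows across $I_m$ by a factor at least $\exp(c'2^{-m}\lambda_m^{1-2\alpha})$, except with probability $\exp(-c''2^{-m}\lambda_m^{1-2\alpha})$. Almost surely, then, the growth exceeds every power of $\lambda_m$ as $m\to\infty$. By Fubini's theorem there is one $\varphi$ for which this holds for almost all $(\ell,v)$.

The propagators of the real system have determinant one, so each has the same norm as its inverse. Hence the propagator from $0$ to one of the ends of $I_m$ also exceeds every power of $\lambda_m$. We can therefore choose smooth data at $t=0$ whose modes are not polynomially bounded, uniformly in time. These data have no solution in $C([0,1];\cH^0)$.
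\end{proof}

\section{Conclusion}

The logarithmic barrier met in~\cite{GMS} and in the theory of hyperbolic equations is sharp if one asks for a modulus of continuity that guarantees well-posedness for every metric. We have shown that, down to the H\"older exponent $1/2$, every obstruction below this barrier is removed by a small random change of lapse and shift. Below $1/2$ this is false. No field equation, symmetry or curvature bound was used.

Several questions remain. The value $0.995$ in Theorem~\ref{thm1}(b) comes from (P1)--(P5) and is not optimal. We do not know whether perturbations that are small in $C^\alpha$, in the original coordinates, suffice for all $\alpha>1/2$. The endpoint $\alpha=1/2$ is open, and so is the question whether the small loss of derivatives can be avoided. Finally, our solutions are weak solutions, obtained as strong limits of solutions for regularised coefficients. We have not addressed the moderateness of all their derivatives, which solvability in Colombeau's algebra would require.

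\begin{thebibliography}{99}\small
\bibitem{BCD} H.~Bahouri, J.-Y.~Chemin, R.~Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.
\bibitem{BCL} K.~Ball, E.~Carlen, E.~Lieb, Sharp uniform convexity and smoothness inequalities for trace norms, Invent. Math. 115 (1994).
\bibitem{Be} R.~Beals, Characterization of pseudodifferential operators and applications, Duke Math. J. 44 (1977).
\bibitem{BL} E.~Bernardi, A.~Lanconelli, Regularization by noise for Gevrey well-posedness of a weakly hyperbolic operator, arXiv:2603.05050.
\bibitem{Bo} J.-M.~Bony, Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires, Ann. Sci. \'Ec. Norm. Sup\'er. 14 (1981).
\bibitem{CG} R.~Catellier, M.~Gubinelli, Averaging along irregular curves and regularisation of ODEs, Stochastic Process. Appl. 126 (2016).
\bibitem{Chr} J.P.R.~Christensen, On sets of Haar measure zero in abelian Polish groups, Israel J. Math. 13 (1972).
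\bibitem{ChG} P.T.~Chru\'sciel, J.D.E.~Grant, On Lorentzian causality with continuous metrics, Class. Quantum Grav. 29 (2012).
\bibitem{Cl} C.J.S.~Clarke, Generalized hyperbolicity in singular spacetimes, Class. Quantum Grav. 15 (1998).
\bibitem{CDS} F.~Colombini, E.~De~Giorgi, S.~Spagnolo, Sur les \'equations hyperboliques avec des coefficients qui ne d\'ependent que du temps, Ann. Scuola Norm. Sup. Pisa 6 (1979).
\bibitem{CDFM} F.~Colombini, D.~Del~Santo, F.~Fanelli, G.~M\'etivier, Time-dependent loss of derivatives for hyperbolic operators with non regular coefficients, Comm. Partial Differential Equations 38 (2013).
\bibitem{CJS} F.~Colombini, E.~Jannelli, S.~Spagnolo, Non-uniqueness in hyperbolic Cauchy problems, Ann. of Math. 126 (1987).
\bibitem{CL} F.~Colombini, N.~Lerner, Hyperbolic operators with non-Lipschitz coefficients, Duke Math. J. 77 (1995).
\bibitem{CM} F.~Colombini, G.~M\'etivier, The Cauchy problem for wave equations with non Lipschitz coefficients, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).
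\bibitem{CHR} M.~Colombo, E.~Hess-Childs, K.~Rowan, Effective Lagrangian regularity and the uniqueness threshold for random H\"older velocity fields, arXiv:2608.05931.
\bibitem{GaGu} L.~Galeati, M.~Gubinelli, Noiseless regularisation by noise, arXiv:2003.14264.
\bibitem{Ge} M.~Gerencs\'er, Regularisation by regular noise, Stoch. Partial Differ. Equ. Anal. Comput. 11 (2023).
\bibitem{GG1} M.~Ghisi, M.~Gobbino, Residual pathologies, arXiv:1908.09496.
\bibitem{GG2} M.~Ghisi, M.~Gobbino, Fifty years of wave equations with time-dependent propagation speeds: a variational perspective and new frontiers, arXiv:2608.24286.
\bibitem{GMS} J.D.E.~Grant, E.~Mayerhofer, R.~Steinbauer, The wave equation on singular space-times, Comm. Math. Phys. 285 (2009).
\bibitem{GJ} M.~Gubinelli, M.~Jara, Regularization by noise and stochastic Burgers equations, Stoch. Partial Differ. Equ. Anal. Comput. 1 (2013).
\bibitem{HSY} B.~Hunt, T.~Sauer, J.~Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, Bull. Amer. Math. Soc. 27 (1992).
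\bibitem{Ly} T.~Lyons, Differential equations driven by rough signals (I): an extension of an inequality of L.~C.~Young, Math. Res. Lett. 1 (1994).
\bibitem{LZ} T.~Lyons, W.~Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, Ast\'erisque 157--158 (1988).
\bibitem{Pe} V.V.~Peller, Hankel operators in the perturbation theory of unitary and self-adjoint operators, Funct. Anal. Appl. 19 (1985).
\bibitem{SV} Y.~Sanchez Sanchez, J.A.~Vickers, Generalised hyperbolicity in spacetimes with Lipschitz regularity, J. Math. Phys. 58 (2017).
\bibitem{VW} J.A.~Vickers, J.P.~Wilson, Generalized hyperbolicity in conical spacetimes, Class. Quantum Grav. 17 (2000).
\end{thebibliography}

\end{document}
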